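# Second variation on RCD spaces and conformal deformations of Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conformal deformation of a finite dimensional Alexandrov space by a semiconcave function again has curvature locally bounded below, with the sharp bound of Riemannian geometry. The main tool is a second variation formula along almost every extremal of an $\mathrm{RCD}(K,N)$ space, obtained from a net of regularized extremals. With it we show that, on every open subset of every $\mathrm{RCD}(K,N)$ space with $N<\infty$, distributional lower bounds on the sectional curvature are equivalent to triangle comparison. This extends Gigli's conjectured characterization, recently established for noncollapsed spaces, to arbitrary reference measures and to local bounds.

## 1. Introduction and motivations

Conformal changes are among the simplest deformations of a Riemannian metric. If $g$ has sectional curvature at least $k$, and $h>0$ satisfies $\nabla^2h\ge\lambda g$, then the sectional curvature of $h^{-2}g$ is at least
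$$kh^2+2\lambda h-|\nabla h|^2.\tag{1.1}$$
Nonsmooth results of this type exist for upper curvature bounds [26] and for lower Ricci bounds [19, 20]. For Alexandrov spaces the question is recorded as open by Gigli [14, Sec. 1], who refers to Petrunin [30]. In this paper we answer it: the bound (1.1) holds on every finite dimensional Alexandrov space (Thm. 21). In particular, multiplying the length element by $e^w$, with $w$ semiconcave, preserves the existence of local lower curvature bounds.

To attack this problem, Gigli defined a distributional Riemann tensor on RCD spaces. He conjectured that such a space is Alexandrov exactly when the sectional curvatures of this tensor are bounded below. We prove this for all finite dimensional RCD spaces, and in local form (Thm. 18).

The main obstacle is the one that Lecke, Luperi Baglini and Giordano [24] describe for $\mathcal C^{1,1}$ metrics. Comparison theorems come from the second variation, which evaluates the curvature along a geodesic, and a distribution has no trace on a curve. Their remedy is to replace the singular data by a net of regular ones, to perform the classical calculus of variations on the net, and to take the standard part, i.e. the limit $\varepsilon\to0$, at the end.

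Our argument resembles this scheme, although we do not need their ring of generalized numbers. The metric of an RCD space cannot be mollified, so we regularize the *field of extremals*, using the heat flow on the scale $e^{-1/\varepsilon}$. The regularized field is an admissible argument of the distributional curvature tensor. It satisfies the classical Riccati inequality up to an error, and the central estimate shows that this error is infinitesimal.

The paper is organized as follows. Section 2 states the results that we quote. In Section 3 we construct the net, and in Section 4 we derive the Euler–Lagrange equation and expand short extremals. Section 5 treats the second variation. In Section 6 we construct parallel fields and deduce triangle comparison. The converse is proved in Section 7, and conformal deformations are the subject of Section 8.

The closest earlier work is the preprint [28]. It proves Conjecture 1.1 of [14] for $n\ge2$: a space is $n$-dimensional Alexandrov of curvature at least $k$ if and only if, with the measure $\mathcal H^n$, it is an $\mathrm{RCD}((n-1)k,n)$ space of full support with distributional sectional curvature at least $k$. That case of Thm. 18 is therefore not new, although our proof does not rely on it. Before that, [11] derived triangle comparison from distributional bounds for $\mathcal C^1$ metrics, and [23] constructed a curvature measure on smoothable Alexandrov spaces. Our results go beyond these statements in three ways.

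1. The reference measure is arbitrary, the space may be collapsed, and $K$, $N$ are unrelated to $k$ and to the dimension.
2. The equivalence holds on each open subset, with no sectional curvature assumption outside it.
3. We solve the conformal deformation problem. The proof uses both previous points, because it passes through a weighted space whose sectional curvature is controlled only near a given point.

## 2. Basic notions

Throughout, $(M,d,m)$ is an $\mathrm{RCD}(K,N)$ space with full support and more than one point. Without loss of generality $K\le0$ and $2\le N<\infty$. The space is proper and geodesic, and it satisfies doubling and Poincaré inequalities uniformly on bounded scales. Geodesics are minimizing and have constant speed. Unlabelled integrals are taken with respect to $m$, and $[z]_B$ is the mean of $z$ over $B$.

### Test objects

We use the calculus of [13, 32]. Set $\mathcal A=W^{1,2}\cap L^\infty$ and
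$$\mathcal T=\{g\in D(\Delta):\ g,|\nabla g|\in L^\infty,\ \Delta g\in\mathcal A\}.$$
This algebra is stable under the heat flow $P_t$ and under composition with smooth functions vanishing at $0$. Its elements with compact support in an open set $U$ form $\mathcal T_c(U)$, and $\mathcal T_c=\mathcal T_c(M)$. Each compact subset of $U$ has a cutoff function in $\mathcal T_c(U)$, see [27].

Let $\mathcal V$ be the space of finite sums $\sum a_i\nabla g_i$ with $a_i\in\mathcal A+\mathbb R$ and $g_i\in\mathcal T$. For $X,Y\in\mathcal V$ we have $|\nabla X|,\operatorname{div}X\in L^2$ and $\langle X,Y\rangle\in\mathcal A$. The covariant derivative is metric and torsion free. We write $Xz=\langle X,\nabla z\rangle$. Integration by parts and density give, for $z\in W^{1,2}$ and $f\in\mathcal A+\mathbb R$,
$$\int\big(Yz\operatorname{div}(fX)-Xz\operatorname{div}(fY)\big)=\int f\,[Y,X]z.\tag{2.1}$$
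For $u\in\mathcal T$ and $z\in\mathcal A$, set
$$\Gamma_u(z)=-\int\big(\nabla^2u(\nabla u,\nabla z)+z\langle\nabla u,\nabla\Delta u\rangle+Kz|\nabla u|^2\big).$$
The Bochner and Bakry–Émery inequalities [10, 13, 32] read
$$\Gamma_u(z)\ge\int z\max\big(|\nabla^2u|^2,(\Delta u)^2/N\big)\qquad(z\ge0),\tag{2.2}$$
$$\|\nabla^2u\|_2^2\le\|\Delta u\|_2^2-K\|\nabla u\|_2^2,\qquad|\nabla P_tu|\le e^{-Kt}P_t|\nabla u|.\tag{2.3}$$

### Curvature bounds

**Definition 1** (cf. [14]). For $X,Y,Z,W\in\mathcal V$, an $L^2$ vector field $V$, $v\in W^{1,2}$ and $f\in\mathcal A$, set
$$\begin{aligned}
\mathbf D_XV(W)&=-\int\big(\langle V,\nabla_XW\rangle+\langle V,W\rangle\operatorname{div}X\big),\\
\mathbf H[v](X,Y)(f)&=-\int\big(Yv\operatorname{div}(fX)+f\langle\nabla v,\nabla_XY\rangle\big),\\
\mathbf R(X,Y,Z,W)(f)&=(\mathbf D_X\nabla_YZ-\mathbf D_Y\nabla_XZ)(fW)-\int f\langle\nabla_{[X,Y]}Z,W\rangle.
\end{aligned}$$

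These expressions are local, so $v$ need only be defined near $\operatorname{supp}f$ if this set is compact. An inequality between such functionals holds *in $U$* if it holds for all $0\le f\in\mathcal T_c(U)$. A functional that is nonnegative in $U$ is a Radon measure there.

Mollification by the heat flow and cutoff approximate functions in $\mathcal A$ boundedly in $W^{1,2}$. They approximate bounded Lipschitz functions in $D(\Delta)$ in the graph norm, with uniformly bounded gradients. By (2.3), the expressions above are continuous under these approximations. Hence it makes no difference whether identities and inequalities are stated for our test objects or for those of [14].

By [14, Sec. 2], $\mathbf R$ is $\mathcal A$-multilinear and has the algebraic symmetries of a curvature tensor. For $v\in\mathcal T$ we have $\mathbf H[v]=\nabla^2v\,m$, so by density $\mathbf H[v]$ is always symmetric and $\mathcal A$-bilinear. Directly from the definition, for $v$ Lipschitz and $\Phi$ smooth,
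$$\mathbf H[\Phi(v)](X,Y)(f)=\mathbf H[v](X,Y)(f\Phi'(v))+\int f\Phi''(v)\,Xv\,Yv.\tag{2.4}$$
Likewise, for $Z=\nabla\theta$ with $\theta\in\mathcal T$,
$$\begin{aligned}\mathbf R(Y,Z,Z,Y)(f)={}&\mathbf H[\tfrac12|Z|^2](Y,Y)(f)+\int\operatorname{div}(fZ)\,\nabla^2\theta(Y,Y)\\&+\int f\big(2\langle\nabla_YZ,\nabla_ZY\rangle-|\nabla_YZ|^2\big).\end{aligned}\tag{2.5}$$

**Definition 2.** Let $U\subseteq M$ be open and $k\in\mathbb R$.

1. We write $\sec\ge k$ in $U$ if $\mathbf R(X,Y,Y,X)\ge k|X\wedge Y|^2m$ in $U$ for all $X,Y\in\mathcal V$.
2. We write $\operatorname{curv}\ge k$ in $U$ if each point of $U$ has a neighborhood in which Alexandrov's triangle comparison for the lower bound $k$ holds.
3. For continuous $v,\lambda$, we write $v''\le\lambda$ in $U$ if $(v\circ\sigma)''\le\lambda\circ\sigma$ as distributions, for every unit speed geodesic $\sigma$ in $U$.

Let $\operatorname{sn}_k$ solve $y''+ky=0$, $y(0)=0$, $y'(0)=1$, and let $\operatorname{md}_k(r)=\int_0^r\operatorname{sn}_k$. Condition 2 is equivalent to local hinge comparison. It is also equivalent to requiring that each point have a neighborhood in which
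$$(\operatorname{md}_kd_p)''\le1-k\operatorname{md}_kd_p\tag{2.6}$$
for all $p$ in that neighborhood, where $d_p=d(p,\cdot)$; see [1].

An *Alexandrov space* is a complete, finite dimensional geodesic space with $\operatorname{curv}\ge k$ everywhere, for some $k$. If its dimension is $n$, it is $\mathrm{RCD}((n-1)k,n)$ with the measure $\mathcal H^n$ [22, 31, 34].

### Structure theory and extremals

**Theorem 3.**

1. [6, 15] There is $n\ge1$ such that the set $\mathcal R$ of points whose only tangent cone is $\mathbb R^n$ has full measure. The tangent module is isometric to $L^2(M;\mathbb R^n)$.
2. [9] Geodesics do not branch. Tangent cones vary continuously along the interior of a geodesic, so the set of interior times at which it lies in $\mathcal R$ is relatively closed.
3. [5, Sec. 3] Let $x\in\mathcal R$ and $\delta>0$. For all small $r$ there are $g_1,\dots,g_n\in\mathcal T_c$ whose Gram determinant $D=\det(\langle\nabla g_i,\nabla g_j\rangle)$ satisfies
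$$\big[\,|D-1|+r^2|\nabla D|^2\,\big]_{B_{3r}(x)}<\delta.\tag{2.7}$$
4. [8, Thm. 10.2] If $v$ is Lipschitz, then at a.e. $y\in\mathcal R$ each blow-up of $v$ is a linear function of norm $|\nabla v|(y)$.
5. [3] For $z\in W^{1,2}$, the representative $z^*(x)=\limsup_{r\to0}[z]_{B_r(x)}$ is continuous along all nonconstant rectifiable curves outside a family of zero $2$-modulus.
6. [21] For $0<\delta<1$ and $s\le1$, the heat kernel satisfies
$$C_\delta^{-1}e^{-d(y,z)^2/((4-\delta)s)}\le m(B_{\sqrt s}(y))\,p_s(y,z)\le C_\delta e^{-d(y,z)^2/((4+\delta)s)}.$$

The functions in item 3 are the components of a harmonic splitting map, multiplied by a cutoff. Item 5 expresses that quasi-every point is a Lebesgue point of a Newtonian function.

For $\phi\in\mathcal T_c$ and $0<T\le1$, consider the variational problem
$$Q_T\phi(y)=\min\Big\{\phi(\gamma_0)+\frac12\int_0^T|\dot\gamma|^2dt:\ \gamma_T=y\Big\}=\min_x\Big\{\phi(x)+\frac{d(x,y)^2}{2T}\Big\}.\tag{2.8}$$
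We set $\bar u_t=Q_t\phi$, $\bar u_0=\phi$ and $\bar b_t=\nabla\bar u_t$. The function $\bar u$ is Lipschitz and compactly supported on $[0,1]\times M$.

**Theorem 4** ([16], [2, Sec. 3], [8]). *For a.e. $y$, problem (2.8) has a unique minimizing curve $\gamma^y$. It is a geodesic of speed $|\bar b_T|(y)$. Moreover $\partial_t\bar u=-\frac12|\bar b|^2$ a.e.*

We call $\gamma^y$ the *extremal* ending at $y$. One choice of $\phi$ will be used twice. Given $p\in M$ and $r>0$, let
$$\phi_j=-r^2\chi_j,\qquad\chi_j\in\mathcal T_c(B_{1/j}(p)),\quad0\le\chi_j\le1=\chi_j(p).\tag{2.9}$$
For $T=1$ and $y\in B_r(p)$ the minimum in (2.8) is negative, so every minimizing curve starts in $B_{1/j}(p)$.

## 3. Preliminary results on regularized extremals

Our net is the Hopf–Cole solution of the viscous Hamilton–Jacobi equation, coupled with its adjoint equation as in [12]. On RCD spaces this approximation was developed in [17, 18], where versions of Lem. 6 and Lem. 7 can be found.

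**Definition 5.** For $\phi\in\mathcal T_c$, $f\in\mathcal T\cap L^1$, $\varepsilon\in(0,1]$ and $0\le t\le T\le1$, set
$$F_t=P_{\varepsilon t}e^{-\phi/2\varepsilon},\qquad u_t=-2\varepsilon\log F_t,\qquad\rho_t=F_t\,P_{\varepsilon(T-t)}(f/F_T),$$
and $b=\nabla u$, $q=\varepsilon\Delta u$. We omit the index $\varepsilon$, and write $\iint$ for integrals over $(0,T)\times M$.

For fixed $\varepsilon$, the function $F$ lies between two positive constants and $F_t-1\in\mathcal T$. Hence $u_t,\rho_t\in\mathcal T$. Both are Lipschitz in $t$ with values in $W^{1,2}$. The curve $\Delta u_t$ is continuous in $L^2$, and it is locally Lipschitz for $t>0$ by analyticity of $P_t$. This justifies the differentiations below. The chain rule gives
$$\partial_tu+\tfrac12|b|^2=q,\qquad\partial_t\rho+\operatorname{div}(\rho b)=-\varepsilon\Delta\rho,\qquad u_0=\phi,\quad\rho_T=f.\tag{3.1}$$
Moreover $\int\rho_t=\int f$.

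**Lemma 6.** *Let $f\ge0$. With $C$ depending only on $K$ and $\phi$:*

1. $|b|+|\partial_tu|+|q|\le C$.
2. $\int f\Delta u_T+\int_0^T\Gamma_u(\rho)\,dt\le\int\rho_0\Delta\phi+CT\|f\|_1$, *and* $\Delta u\le C$.
3. $\|\rho_t\|_p\le C\|f\|_p$ *for* $2\le p\le\infty$, *and* $\varepsilon\iint|\nabla\rho|^2\le C\|f\|_2^2$.

*Proof.* The bounds $|\nabla F|\le C\varepsilon^{-1}F$ and $|\Delta F|\le C\varepsilon^{-2}F$ hold at $t=0$. They persist by (2.3) and the positivity of $P_t$, which proves claim 1.

For $z\in\mathcal A$, the first equation in (3.1) gives
$$\int z\,\partial_t\Delta u=-\int\langle\varepsilon\nabla z+zb,\nabla\Delta u\rangle-\Gamma_u(z)-K\int z|b|^2.$$
Let $\beta(s)=s$ or $\beta(s)=s^2/2$. Taking $z=\rho\beta'(\Delta u)$ and using the second equation, we get
$$\frac d{dt}\int\rho\beta(\Delta u)=-\varepsilon\int\rho\beta''(\Delta u)|\nabla\Delta u|^2-\Gamma_u(\rho\beta'(\Delta u))-K\int\rho\beta'(\Delta u)|b|^2.\tag{3.2}$$
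The choice $\beta(s)=s$ gives the first part of claim 2. Since $\Gamma_u(\rho)\ge0$ and $f$, $T$ are arbitrary, the second part follows. Finally,
$$-\frac d{dt}\int\rho^p=(p-1)\int\rho^p\Delta u-\varepsilon p(p-1)\int\rho^{p-2}|\nabla\rho|^2,$$
and Gronwall's lemma gives claim 3. ∎

We next identify the standard parts of these nets.

**Lemma 7.** *Let $f\ge0$ and $t\in[0,T]$. As $\varepsilon\to0$, we have $u_t\to\bar u_t$ locally uniformly and $b_t\to\bar b_t$ in $L^2_{\rm loc}$. Moreover $\rho_t\to\bar\rho_t$ weakly in $L^2$ and weakly-star in $L^\infty$, where $\bar\rho_tm$ is the image of $fm$ under $y\mapsto\gamma^y_t$. For Borel functions $z\ge0$,*
$$\int z(\gamma^y_t)\,dm(y)\le C\int z.\tag{3.3}$$

*Proof.* Fix $y$. By Thm. 3.6 and the Bishop–Gromov inequality, $-4s\log p_s(y,\cdot)\to d(y,\cdot)^2$ locally uniformly as $s\to0$, and
$$\limsup_{s\to0}\,4s\log\int_{M\setminus B_R(y)}p_s(y,\cdot)\le-R^2/2.$$
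Laplace's method therefore applies. If $v^\varepsilon$ is uniformly bounded and converges locally uniformly to a continuous $v$, then $-2\varepsilon\log P_{\varepsilon\tau}e^{-v^\varepsilon/2\varepsilon}(y)\to Q_\tau v(y)$. Furthermore, the probability measures proportional to $p_{\varepsilon\tau}(y,\cdot)e^{-v^\varepsilon/2\varepsilon}m$ concentrate on the minimizers of $v+d(y,\cdot)^2/2\tau$.

Taking $v^\varepsilon=\phi$ gives $u_t\to\bar u_t$, locally uniformly by Lem. 6.1. Now take $v^\varepsilon=u_t$ and $\tau=T-t>0$. For a.e. $y$ the only minimizer is $\gamma^y_t$. Thus, for bounded continuous $z$,
$$\int z\rho_t=\int f\,\frac{P_{\varepsilon(T-t)}(zF_t)}{F_T}\longrightarrow\int f(y)z(\gamma_t^y)\,dm(y).$$
Together with Lem. 6.3 this gives the convergence of $\rho_t$. Letting $f\uparrow1$ gives (3.3).

For a cutoff $\chi$, the bounds $\Delta u\le C$ and $|b|\le C$ show that $\int\chi|\Delta u_t|$ is bounded. An integration by parts then yields $\int\chi|\nabla(u_t-u'_t)|^2\le C\sup_{\operatorname{supp}\chi}|u_t-u'_t|$ for any two members $u,u'$ of the net. Hence $b_t$ converges in $L^2_{\rm loc}$. ∎

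The following lemma supplies the infinitesimals needed later.

**Lemma 8.** *Let $f=\zeta^2$ with $\zeta\in\mathcal T_c$. As $\varepsilon\to0$:*

1. *For each $\omega\in L^2((0,T)\times M)$,*
$$\varepsilon\iint|\omega|\,(\rho+|\nabla\rho|)\,(1+|\nabla^2u|+|\Delta u|)\to0.$$
2. *Both $\varepsilon\nabla^2\rho$ and $a:=\rho\nabla q-\varepsilon(\Delta\rho)b$ tend to zero weakly in $L^2((0,T)\times M)$.*

*Proof.* Constants may now depend on $f$ and $N$. Since $-\int f\Delta u_T\le C\|\nabla f\|_1$, Lem. 6.2 and (2.2) give
$$\int_0^T\Gamma_u(\rho)\,dt+\iint\rho\big(1+|\nabla^2u|^2+(\Delta u)^2\big)\le C.\tag{3.4}$$
Positivity of $\Gamma_u$ implies $|\Gamma_u(\rho q)|\le\|q\|_\infty\Gamma_u(\rho)$. Hence (3.2) for $\beta(s)=s^2/2$, multiplied by $\varepsilon$, gives
$$\iint\rho|\nabla q|^2\le C.\tag{3.5}$$

Let $\chi$ be a cutoff equal to $1$ on $\operatorname{supp}f$, so that $|\nabla f|\le C\sqrt{f\chi}$. By (2.3), the Cauchy–Schwarz inequality, and Lem. 6.3 for the terminal value $\chi$,
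$$|\nabla\rho|\le C\varepsilon^{-1}\rho+CF_tP_{\varepsilon(T-t)}\big(\sqrt{f\chi}/F_T\big)\le C\varepsilon^{-1}\rho+C\sqrt\rho.$$
Thus $\varepsilon(\rho+|\nabla\rho|)/\sqrt\rho\le C(\sqrt\rho+\varepsilon)$. This quotient is bounded, and it is small where $\rho$ is small. On each set $\{\rho\ge\delta\}$ it tends to zero in $L^2$, by Lem. 6.3. It therefore tends to zero in measure. Claim 1 follows from (3.4), the Cauchy–Schwarz inequality and dominated convergence.

Multiplying the second equation in (3.1) by $\Delta\rho$, we find
$$\varepsilon\iint(\Delta\rho)^2\le\tfrac12\|\nabla f\|_2^2+\iint\Big(\nabla^2u(\nabla\rho,\nabla\rho)-\tfrac12\Delta u|\nabla\rho|^2-\rho\,\Delta u\,\Delta\rho\Big).\tag{3.6}$$
As in [25], for $\delta>0$ an integration by parts gives
$$\int\frac{|\nabla\rho|^4}{(\rho+\delta)^2}=\int\frac{|\nabla\rho|^2\Delta\rho+2\nabla^2\rho(\nabla\rho,\nabla\rho)}{\rho+\delta}.$$
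Hence, by (2.3), $\big\||\nabla\rho|^2/\rho\big\|_2\le3\|\Delta\rho\|_2+C\|\nabla\rho\|_2$. Set $A^2=\varepsilon^2\iint(\Delta\rho)^2$. By (3.4), the function $\rho(|\nabla^2u|+|\Delta u|)$ is bounded in $L^2$. So (3.6), multiplied by $\varepsilon$, gives $A^2\le C+CA$.

Consequently $\varepsilon\Delta\rho$ and $\varepsilon\nabla^2\rho$ are bounded in $L^2$. They tend to zero weakly, because $\varepsilon\nabla\rho\to0$ in $L^2$ and we can integrate by parts against a dense set of test tensors. Since $b$ is bounded and converges locally in measure, $\varepsilon(\Delta\rho)b$ also tends to zero weakly.

Finally, $\rho\nabla q$ is bounded in $L^2$ by (3.5). For $X\in\mathcal V$ and bounded $\eta=\eta(t)$, claim 1 gives
$$\iint\eta\rho\,Xq=-\varepsilon\iint\eta\,\Delta u\,(X\rho+\rho\operatorname{div}X)\to0.\qquad∎$$

Every $f\in\mathcal T_c$ is a difference of two squares, since $4f=(\chi+f)^2-(\chi-f)^2$. As $\rho$ is linear in $f$, claim 2 holds for all $f\in\mathcal T_c$.

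## 4. First variation and short extremals

From (3.1) we obtain the Euler–Lagrange equation of the net,
$$\partial_t(\rho b)=-\operatorname{div}(\rho b)\,b-\rho\nabla_bb+a.\tag{4.1}$$
Its standard part says that extremals have zero acceleration. This is a form of the differentiation formula of [17].

**Lemma 9.** *Let $z\in W^{1,2}$ have compact support, $g\in\mathcal T_c$ and $s\in[0,T]$. For a.e. $y$, with $\gamma=\gamma^y$,*
$$z(y)-z(\gamma_s)=\int_s^T(\bar b_tz)(\gamma_t)\,dt,\qquad(\bar b_Tg)(y)-(\bar b_sg)(\gamma_s)=\int_s^T\nabla^2g(\bar b_t,\bar b_t)(\gamma_t)\,dt.$$

*Proof.* By (3.1) and (4.1),
$$\frac d{dt}\int\rho z=\int\langle\rho b+\varepsilon\nabla\rho,\nabla z\rangle,\qquad\frac d{dt}\int\rho\,bg=\int\big(\rho\nabla^2g(b,b)+\langle a,\nabla g\rangle\big).$$
Integrate over $[s,T]$ and apply Lem. 7 and Lem. 8. We get the two claims integrated against an arbitrary $0\le f\in\mathcal T_c$. ∎

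**Lemma 10.** *Let $X=\nabla\phi$, $0\le f\in\mathcal T_c$ and $\delta_X=\operatorname{div}(fX)$. As $T\to0$:*

1. *In $L^2$,*
$$\bar b_T=X-T\nabla_XX+o(T),\qquad\bar u_T=\phi-\tfrac T2|X|^2+\tfrac{T^2}2\nabla^2\phi(X,X)+o(T^2).$$
2. *For $\sigma\in[0,1]$, the functions $(\bar\rho_{\sigma T}-f)/T$ are bounded in $L^2$, uniformly in $\sigma$, and converge weakly to $(1-\sigma)\delta_X$.*

*Proof.* Let $z=u-\phi$. By (3.1),
$$\frac d{dt}\,\frac12\int|\nabla z|^2=-\varepsilon\int\Delta z\,\Delta u-\int\nabla^2\phi(b,\nabla z)+\frac12\int\Delta u\,|\nabla z|^2.$$
The first term on the right is at most $\varepsilon\|\nabla z\|_2\|\nabla\Delta\phi\|_2$, and $\Delta u\le C$. Using Gronwall's lemma and letting $\varepsilon\to0$, we get
$$\|\bar b_T-X\|_2\le e^{CT}\int_0^T\|\nabla_{\bar b_t}X\|_2\,dt.$$
So $\bar b_T\to X$, and then $\limsup\|\bar b_T-X\|_2/T\le\|\nabla_XX\|_2$. By Thm. 4, $(\bar u_T-\phi)/T\to-\frac12|X|^2$ in $L^2$. The gradients therefore converge to $-\nabla_XX$ weakly, and strongly by the norm bound. Inserting this into $\partial_t\bar u=-\frac12|\bar b|^2$ completes the proof of claim 1.

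Let $\mu=\sup_t\|\rho_t-f\|_2$. Again by (3.1),
$$-\frac d{dt}\int(\rho-f)^2=\int(\rho^2-f^2)\Delta u+2\int(\rho-f)(bf+\varepsilon\Delta\rho)\le\int(\rho^2-f^2)\Delta z+C\mu.$$
We have $-\int f^2\Delta z_t=-\int z_t\Delta(f^2)\le Ct$. To bound the remaining term, let $\tilde\rho$ be the net with terminal time $t$ and terminal value $\rho_t^2$. Then Lem. 6 gives
$$\int\rho_t^2\Delta z_t\le\int(\tilde\rho_0-\tilde\rho_t)\Delta\phi+Ct=-\int_0^t\!\!\int\langle\tilde\rho b+\varepsilon\nabla\tilde\rho,\nabla\Delta\phi\rangle+Ct\le C(t+\sqrt\varepsilon).$$
Hence $\mu^2\le CT\mu+CT(T+\sqrt\varepsilon)$, with $C$ independent of $T$ and $\varepsilon$. It follows that $\|\bar\rho_t-f\|_2\le CT$. For $g\in\mathcal T_c$, Lem. 9 identifies the weak limit:
$$\frac1T\int g(\bar\rho_{\sigma T}-f)=-\frac1T\int_{\sigma T}^T\!\int\bar\rho\,\bar bg\longrightarrow(1-\sigma)\int g\,\delta_X.\qquad∎$$

Since $\bar b$ is bounded, it follows that at time $t=\sigma T$, weakly and boundedly in $L^2$,
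$$\begin{aligned}
T^{-1}(\bar\rho\,\bar b-fX)&\rightharpoonup(1-\sigma)\delta_XX-\sigma f\nabla_XX,\\
T^{-1}(\bar\rho\,\bar b\otimes\bar b-fX\otimes X)&\rightharpoonup(1-\sigma)\delta_XX\otimes X-\sigma f(\nabla_XX\otimes X+X\otimes\nabla_XX).
\end{aligned}\tag{4.2}$$

We can now compare the two meanings of a Hessian bound. Global versions of the two implications are due to [4] and [29], respectively. We need a local statement.

**Lemma 11.** *Let $v$ be locally Lipschitz and $\lambda$ continuous on $U$. Then $v''\le\lambda$ in $U$ if and only if $\mathbf H[v](X,X)\le\lambda|X|^2m$ in $U$ for all $X=\nabla g$ with $g\in\mathcal T_c$. In this case the latter inequality holds for all $X\in\mathcal V$.*

*Proof.* Assume $v''\le\lambda$. Take $\phi=g$, $0\le f\in\mathcal T_c(U)$ and $T$ small, and put $\Theta(t)=\int v\bar\rho_t$. Integrating the hypothesis along the extremals gives
$$\Theta(0)-2\Theta(T/2)+\Theta(T)\le\frac{T^2}4\int f\lambda|X|^2+o(T^2).$$
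The left side equals $T\int_0^1\operatorname{sgn}(\sigma-\frac12)\Theta'(\sigma T)\,d\sigma$, where $\Theta'=\int\bar\rho\,\bar bv$. By (4.2), this is $\frac{T^2}4\mathbf H[v](X,X)(f)+o(T^2)$, as required.

In particular, for $g_i\in\mathcal T_c$ the functionals $\lambda\langle\nabla g_i,\nabla g_j\rangle m-\mathbf H[v](\nabla g_i,\nabla g_j)$ form a positive semidefinite matrix of measures. Contracting it with coefficients in $\mathcal T$, and approximating, gives the inequality for all $X\in\mathcal V$.

Conversely, consider a geodesic in $U$ from $p$ to $p'$. It suffices to treat its proper subsegments, so by Thm. 3.2 we may assume that it is the only geodesic between its endpoints. Let $\chi\in\mathcal T_c(U)$ be a cutoff equal to $1$ near it. Take $T=1$ and $\phi=\phi_j$ as in (2.9), with $r>d(p,p')$. Let $0\le f\in\mathcal T_c(B_{1/j}(p'))$ have integral $1$. By the Arzelà–Ascoli theorem, the extremals ending in $\operatorname{supp}f$ converge uniformly to our geodesic as $j\to\infty$. By (4.1),
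$$\frac d{dt}\int\chi\rho\,bv=\mathbf H[v](b,b)(\chi\rho)+\int\rho\,(b\chi)(bv)+\int\chi\langle a,\nabla v\rangle.$$
The first term on the right is at most $\int\chi\rho\lambda|b|^2$. For $j$ large, the time integrals of the other two tend to zero with $\varepsilon$. Hence
$$\Theta''(t)\le\int f(y)\lambda(\gamma_t^y)|\dot\gamma^y|^2\,dm(y)$$
as distributions, and we let $j\to\infty$. ∎

## 5. Second variation and the accessory integral

In this section and the next, $T=1$. Let $g_0,\dots,g_l\in\mathcal T_c$, let $c:[0,1]\to\mathbb R^{l+1}$ be smooth, and set
$$\psi_t=\sum_ic_i(t)g_i,\qquad Y_t=\nabla\psi_t.$$
Replacing the curvature by its lower bound $k$ in the classical second variation, we define the *accessory integral*
$$I_c(y)=\int_0^1\Big(|\partial_tY+\nabla_{\bar b}Y|^2-k|Y\wedge\bar b|^2\Big)(t,\gamma^y_t)\,dt.$$
By (3.3), $I_c\in L^1(M)$.

We shall differentiate $\int\rho\,\nabla^2u(Y,Y)$ in time; see [33] for related matrix inequalities in Euclidean space. The viscosity produces the error
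$$E(t)=\mathbf H[q](Y,Y)(\rho)-\varepsilon\int\Delta\rho\,\nabla^2u(Y,Y).$$
Our estimates do not show that either term is small, but their leading parts cancel.

**Lemma 12.** *For every $f\in\mathcal T_c$, we have $\int_0^1E\,dt\to0$ as $\varepsilon\to0$.*

*Proof.* By linearity we may assume $f=\zeta^2$. Put $\ell=\Delta\psi$, $G=\nabla^2\psi$ and $\pi=\operatorname{div}(\rho Y)=Y\rho+\rho\ell\in\mathcal A$. We regard Hessians as symmetric operators. Since $\nabla^2u(Y,Y)=Y(Yu)-\langle GY,b\rangle$, we have
$$E=-\int\langle GY,a\rangle+\varepsilon\int\big(Y\pi\,\Delta u+\pi\ell\,\Delta u-Y(Yu)\,\Delta\rho\big).$$
For $v\in\mathcal T$ and $z\in W^{1,2}$, identity (2.1) reads
$$\int Yz\,\Delta v=\int\langle\nabla z,\nabla^2v\,Y+(\ell-G)\nabla v\rangle.$$
We apply it to $(z,v)=(\pi,u)$ and to $(z,v)=(Yu,\rho)$, and insert
$$\nabla\pi=\nabla^2\rho\,Y+(\ell+G)\nabla\rho+\rho\nabla\ell,\qquad\nabla(Yu)=\nabla^2u\,Y+Gb.$$
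The two occurrences of $\langle\nabla^2\rho\,Y,\nabla^2u\,Y\rangle$ cancel, and we are left with
$$\begin{aligned}
E={}&-\int\langle GY,a\rangle+\int\langle\varepsilon\nabla^2\rho\,Y,(\ell-2G)b\rangle+\varepsilon\int\rho\langle\nabla\ell,(\ell-G)b\rangle\\
&+\varepsilon\int\Big(\langle2G\nabla\rho+\rho\nabla\ell,\nabla^2u\,Y\rangle+\ell\langle\nabla\rho,(\ell-G)b\rangle+\pi\ell\,\Delta u\Big).
\end{aligned}$$
Now integrate in time. The first two terms tend to zero by Lem. 8.2, because $(\ell-2G)b$ converges strongly in $L^2$. The third is $O(\varepsilon)$. The last tends to zero by Lem. 8.1 with $\omega=|G|+|\ell|+|\nabla\ell|$. ∎

**Theorem 13 (Second variation).** *Assume that $\sec\ge k$ in $U$, that $g_i\in\mathcal T_c(U)$ and that $c(0)=0$. Then*
$$\mathbf H[Q_1\phi](Y_1,Y_1)\le I_c\,m\quad\text{in }M.$$

*Proof.* Let $0\le f\in\mathcal T_c$ and $J(t)=\mathbf H[u](Y,Y)(\rho)$. This is a Lipschitz function with $J(0)=0$. By (3.1), and then by (2.5) with $Z=b$,
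$$\begin{aligned}
J'&=E-\mathbf H[\tfrac12|b|^2](Y,Y)(\rho)-\int\operatorname{div}(\rho b)\nabla^2u(Y,Y)+2\int\rho\,\nabla^2u(Y,\partial_tY)\\
&=E-\mathbf R(Y,b,b,Y)(\rho)+\int\rho\big(2\langle\nabla_Yb,\partial_tY+\nabla_bY\rangle-|\nabla_Yb|^2\big).
\end{aligned}$$
The field $Y$ vanishes outside a compact subset of $U$. In the curvature term we can therefore multiply $\rho$ by a cutoff and apply the hypothesis. Completing the square gives
$$\mathbf H[u_1](Y_1,Y_1)(f)\le\int_0^1E\,dt+\iint\rho\big(|\partial_tY+\nabla_bY|^2-k|Y\wedge b|^2\big).$$
Apart from $E$, no second derivative of $u$ remains, so we can take standard parts. The last bracket converges strongly in $L^1$, and the claim follows from Lem. 7 and Lem. 12. ∎

## 6. Parallel fields

To estimate the infimum of the accessory integral, we need parallel fields along the extremals. For noncollapsed spaces, a theory of parallel transport is given in [7]. Here we solve an ODE along each extremal separately. This requires that gradients of test functions span an $n$-dimensional space at *every* time, and not only at almost every time. The proof uses a weighted maximal function argument in the spirit of [5].

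**Lemma 14.** *There are countably many $n$-tuples in $\mathcal T_c$, with Gram determinants $D_j$, with the following property. For each $\phi$ and a.e. $y$, the functions $D_j^*\circ\gamma^y$ are continuous and have no common zero in $(0,1]$.*

*Proof.* Choose the $D_j$ to be $W^{1,2}$-dense among all such Gram determinants. Continuity follows from Thm. 3.5. Indeed, for a family of zero $2$-modulus, some nonnegative $L^2$ function has infinite integral along each member. By (3.3), almost no extremal belongs to such a family.

For a.e. $y$ we have $\gamma^y_t\in\mathcal R$ for $t=1$ and for a.e. $t$. By Thm. 3.2, this then holds for all $t\in(0,1]$. It remains to show that almost no extremal meets
$$\mathcal Z=\{x\in\mathcal R:\ D_j^*(x)=0\text{ for all }j\}.$$

We fix first $\eta>0$ and then $\delta>0$, small in terms of $K$ and $N$. Let $\mathcal Z_i$ be the set of $x\in\mathcal Z$ such that, for each $r\le1/i$, some $D_j$ satisfies (2.7). By Thm. 3.3, $\mathcal Z=\bigcup_i\mathcal Z_i$. Write $\mathfrak s(B_r(x))=m(B_r(x))/r$.

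Let $x\in\mathcal Z_i$ and $r\le1/i$, let $D=D_j$ satisfy (2.7), and let $z\in\mathcal Z_i\cap B_r(x)$. Suppose that $s\,[|\nabla D|^2]_{B_s(z)}\le\eta/r$ for all $s\le r/5$. Summing the Poincaré inequality over dyadic balls gives $|D^*(z)-1|\le C(\sqrt\eta+\delta)<1$, a contradiction. So there is $s\le r/5$ with
$$\mathfrak s(B_s(z))\le\frac r\eta\int_{B_s(z)}|\nabla D|^2.$$
By the $5r$-covering lemma, $\mathcal Z_i\cap B_r(x)$ is covered by balls $B$, with centers in $\mathcal Z_i$ and radii at most $r$, such that
$$\sum\mathfrak s(B)\le\frac{Cr}\eta\int_{B_{3r}(x)}|\nabla D|^2\le\frac{C\delta}\eta\,\mathfrak s(B_r(x))\le\frac12\,\mathfrak s(B_r(x)).$$
By iteration, this sum can be made arbitrarily small.

The extremals have bounded speed. If one meets a ball $B$ of radius $s\le1$, it spends a time at least $s/C$ in the concentric ball of radius $2s$. By (3.3) and doubling, $m\{y:\gamma^y\text{ meets }B\}\le C\mathfrak s(B)$. Hence almost no extremal meets $\mathcal Z_i\cap B_r(x)$, and countably many of these sets cover $\mathcal Z$. ∎

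Let $g_1,g_2,\dots$ list the entries of these tuples, and let $g_0\in\mathcal T_c$ be arbitrary. Let $\mathcal C$ be the countable set of polynomial paths $c=(c_0,\dots,c_l)$, $l\in\mathbb N$, with rational coefficients, $c(0)=0$ and $c(1)=e_0:=(1,0,\dots,0)$. For $\xi,v\in\mathbb R^n$ with $k|\xi|^2<\pi^2$, put
$$\Xi(\xi,v)=|v^\top|^2+|\xi|\,\frac{\operatorname{sn}_k'|\xi|}{\operatorname{sn}_k|\xi|}\,|v^\perp|^2.$$
Here $v^\top$ and $v^\perp$ are the components parallel and orthogonal to $\xi$. With $\Xi(0,v)=|v|^2$, this function is continuous.

**Lemma 15.** *For a.e. $y$ with $k|\bar b_1(y)|^2<\pi^2$, we have $\inf_{c\in\mathcal C}I_c(y)\le\Xi(\bar b_1(y),\nabla g_0(y))$.*

*Proof.* By Thm. 3.1 we regard vector fields as $\mathbb R^n$-valued Borel functions. Fix a generic $y$ and $\tau\in(0,1)$. Let $A(t)$ and $B(t)$ be the $n\times(l+1)$ matrices whose columns are $\nabla g_i$ and $\nabla_{\bar b_t}\nabla g_i$ at $\gamma_t^y$. Then $A$ is bounded, and $B\in L^2(0,1)$ by (3.3). Let $\xi(t)=\bar b_t(\gamma^y_t)$. By Thm. 4 and (3.3), $|\xi(t)|=r:=|\xi(1)|$ for a.e. $t$. We have
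$$I_c(y)=\int_0^1\big(|A\dot c+Bc|^2-k|Ac\wedge\xi|^2\big)\,dt.$$
This is continuous in $c\in W^{1,2}(0,1)$, so we may use any $W^{1,2}$ path from $0$ to $e_0$.

By Lem. 9, $A^{\mathsf T}A$ and $A^{\mathsf T}\xi$ agree with absolutely continuous functions, a.e. and at $t=1$. Their derivatives are
$$(A^{\mathsf T}A)'=A^{\mathsf T}B+B^{\mathsf T}A,\qquad(A^{\mathsf T}\xi)'=B^{\mathsf T}\xi.\tag{6.1}$$
By Lem. 14 and compactness, for $l$ large the continuous version of $A^{\mathsf T}A$ has rank $n$ on all of $[\tau,1]$. Its $n$-th largest eigenvalue is then bounded away from zero. Thus the right inverse $A^+=A^{\mathsf T}(AA^{\mathsf T})^{-1}$ exists at $t=1$ and is essentially bounded on $[\tau,1]$.

The linear ODE $\dot e=-A^+Be$ has $L^2$ coefficients on $[\tau,1]$, and its solutions satisfy $A\dot e+Be=0$. By (6.1), the products $\langle Ae,A\tilde e\rangle$ and $\langle Ae,\xi\rangle$ are constant for any solutions $e,\tilde e$. These are our parallel fields.

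Let $v=\nabla g_0(y)$. Choose solutions $e^\top,e^\perp$ whose terminal values have sum $e_0$ and are mapped by $A(1)$ to $v^\top,v^\perp$. Let $\alpha,\beta$ be Lipschitz functions vanishing on $[0,\tau]$, with $\alpha(1)=\beta(1)=1$. For $c=\alpha e^\top+\beta e^\perp$,
$$I_c(y)=|v^\top|^2\int_0^1\dot\alpha^2\,dt+|v^\perp|^2\int_0^1(\dot\beta^2-kr^2\beta^2)\,dt.$$
As $\tau\to0$, we can let $\alpha\to t$ and $\beta\to\operatorname{sn}_k(rt)/\operatorname{sn}_k(r)$ in $W^{1,2}$, the latter meaning $t$ if $r=0$. The limit of $I_c(y)$ is $\Xi(\xi(1),v)$. ∎

### 6.1. Toponogov's theorem

**Theorem 16.** *If $\sec\ge k$ in $U$, then $\operatorname{curv}\ge k$ in $U$.*

*Proof.* Let $B_{3r}(p)\subseteq U$ and $4kr^2<\pi^2$. Take $\phi=\phi_j$ as in (2.9). For $j$ large, the extremals ending in $B_r(p)$ have length less than $2r$ and stay in $B_{2r}(p)$. Multiply all $g_i$ by a cutoff in $\mathcal T_c(U)$ equal to $1$ on $B_{2r}(p)$. This does not change $I_c$ on $B_r(p)$.

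Let $Y=\nabla g_0$. By Thm. 13, $\mathbf H[Q_1\phi_j](Y,Y)\le I_cm$ in $B_r(p)$ for all $c\in\mathcal C$. The left side is thus a Radon measure. Its singular part is nonpositive, and its density is at most $\inf_cI_c$. By Lem. 15,
$$\mathbf H[Q_1\phi_j](Y,Y)\le\Xi(\nabla Q_1\phi_j,Y)\,m\quad\text{in }B_r(p).$$
On this ball, $Q_1\phi_j\to\frac12d_p^2-r^2$ uniformly. By Thm. 4, also $|\nabla Q_1\phi_j|\to d_p=|\nabla\frac12d_p^2|$ in $L^\infty$. The gradients therefore converge strongly in $L^2$, and
$$\mathbf H[\tfrac12d_p^2](Y,Y)\le\Xi(d_p\nabla d_p,Y)\,m\quad\text{in }B_r(p).$$
Apply (2.4) with the smooth function $\Phi(s)=\operatorname{md}_k\sqrt{2s}$. At $s=d_p^2/2$ we have $\Phi'=\operatorname{sn}_k(d_p)/d_p>0$ and $\Phi'+d_p^2\Phi''=\operatorname{sn}_k'(d_p)$. We obtain
$$\mathbf H[\operatorname{md}_kd_p](Y,Y)\le\operatorname{sn}_k'(d_p)|Y|^2m=(1-k\operatorname{md}_kd_p)|Y|^2m.$$
By Lem. 11, (2.6) holds in $B_r(p)$. Since $r$ can be chosen locally uniformly in $p$, the proof is complete. ∎

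## 7. The necessary condition

For the converse we compare two fields of short extremals. Let $\psi,\theta\in\mathcal T_c$ and $\phi=\psi+\theta$, and set $X=\nabla\phi$, $Y=\nabla\psi$, $Z=\nabla\theta$. Write $\bar b^\phi_t=\nabla Q_t\phi$. Let $x^\phi(y)$ be the initial point of the extremal for $\phi$ that reaches $y$ at time $T$, and use the same notation for $\psi$. For $0\le f\in\mathcal T_c$, set
$$\mathcal D(T)=\int f\Big\{\frac T2|\bar b_T^\phi-\bar b_T^\psi|^2+\theta(x^\phi)-Q_T\theta(x^\psi)\Big\}.$$
The next lemma holds with no assumption on the sectional curvature.

**Lemma 17.** *We have*
$$\lim_{T\to0}\frac{\mathcal D(T)}{T^3}=\frac16\mathbf R(Y,Z,Z,Y)(f)+\frac12\int f|\nabla_ZY|^2.$$

*Proof.* We abbreviate $\theta_{VW}=\nabla^2\theta(V,W)$, $\delta_V=\operatorname{div}(fV)$ and
$$\alpha=\nabla_YY,\quad\beta=\nabla_ZY,\quad\mu=\nabla_YZ,\quad\nu=\nabla_ZZ,$$
so that $\nabla_XX=\alpha+\beta+\mu+\nu$. By Lem. 10.1, the function $e_T=\theta-Q_T\theta$ satisfies, in $L^2$,
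$$e_T=\tfrac T2|Z|^2-\tfrac{T^2}2\theta_{ZZ}+o(T^2),\qquad\nabla e_T=T\nu+o(T).$$
We split $\mathcal D=\mathcal D_1+\mathcal D_2+\mathcal D_3$, where
$$\mathcal D_1=\int f\Big\{\frac T2|\bar b_T^\phi-\bar b_T^\psi|^2+\theta(x^\phi)-\theta(x^\psi)\Big\},\quad\mathcal D_2=\int fe_T,\quad\mathcal D_3=\int f\big(e_T(x^\psi)-e_T\big).$$
Below, $\simeq$ denotes equality up to $o(T^3)$.

By Lem. 9 and Taylor's formula,
$$\int f\theta(x^\phi)=\int f\big(\theta-T\langle Z,\bar b_T^\phi\rangle\big)+\int_0^Tt\int\bar\rho_t^\phi\,\nabla^2\theta(\bar b^\phi_t,\bar b^\phi_t)\,dt.$$
By (4.2), the last term is
$$\simeq\frac{T^2}2\int f\theta_{XX}+T^3\int\Big(\frac16\delta_X\theta_{XX}-\frac23f\langle\mu+\nu,\nabla_XX\rangle\Big).$$
Subtract the corresponding formula for $\psi$. Completing the square, and using $\bar b_T^\phi-\bar b_T^\psi-Z=-T(\beta+\mu+\nu)+o(T)$, we get
$$\begin{aligned}\mathcal D_1\simeq{}&-\frac T2\int f|Z|^2+\frac{T^2}2\int f(\theta_{XX}-\theta_{YY})+\frac{T^3}6\int(\delta_X\theta_{XX}-\delta_Y\theta_{YY})\\&+T^3\int f\Big(\frac12|\beta+\mu+\nu|^2-\frac23\langle\mu+\nu,\alpha+\beta+\mu+\nu\rangle+\frac23\langle\mu,\alpha\rangle\Big).\end{aligned}$$
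By Thm. 4, $\mathcal D_2'=\frac12\int f|Z|^2+\int\delta_Ze_T+\frac12\int f|\nabla e_T|^2$. Hence
$$\mathcal D_2\simeq\frac T2\int f|Z|^2-\frac{T^2}2\int f\theta_{ZZ}+\frac{T^3}6\int\big(f|\nu|^2-\delta_Z\theta_{ZZ}\big).$$
By Lem. 9,
$$\mathcal D_3=T\int\delta_Ye_T-\int_0^T\!\!\int\langle\bar\rho_t^\psi\bar b_t^\psi-fY,\nabla e_T\rangle\,dt.$$
Since $\nabla e_T/T$ converges strongly, (4.2) gives
$$\mathcal D_3\simeq-T^2\int f\theta_{YZ}-\frac{T^3}2\int\big(\delta_Y(\theta_{ZZ}+\theta_{YZ})-f\langle\alpha,\nu\rangle\big).$$

In the sum, the terms of order $T$ and $T^2$ cancel because $X=Y+Z$. The coefficient of $T^3$ is
$$\begin{aligned}&\frac12\int f|\beta|^2+\frac16\int\Big(\delta_Z\theta_{YY}-\delta_Y\theta_{YZ}+f\big(2\langle\mu,\beta\rangle-|\mu|^2-\langle\alpha,\nu\rangle\big)\Big)\\&\qquad+\frac13\int\big(\delta_Z\theta_{YZ}-\delta_Y\theta_{ZZ}-f\langle\mu-\beta,\nu\rangle\big).\end{aligned}$$
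The second integral is $\mathbf R(Y,Z,Z,Y)(f)$ by (2.5). The third vanishes by (2.1) with $z=\frac12|Z|^2$. ∎

**Theorem 18.** *Let $(M,d,m)$ be an $\mathrm{RCD}(K,N)$ space with $N<\infty$ and full support. Let $U\subseteq M$ be open and $k\in\mathbb R$. Then $\sec\ge k$ in $U$ if and only if $\operatorname{curv}\ge k$ in $U$.*

*Proof.* One implication is Thm. 16. Assume that $\operatorname{curv}\ge k$ in $U$, and let $0\le f\in\mathcal T_c(U)$.

We first identify the angle between the two extremals at a generic point $y$. By Thm. 3.4, applied to $Q_T\phi$, $Q_T\psi$ and their sum, a common blow-up at $y$ consists of linear functions $\langle\xi,\cdot\rangle$ and $\langle\eta,\cdot\rangle$. The vectors $\xi,\eta$ have the same inner products as $\bar b^\phi_T(y),\bar b^\psi_T(y)$. The extremal $\gamma$ for $\phi$ has speed $|\xi|$, and (2.8) gives
$$Q_T\phi(\gamma_{T-s})-Q_T\phi(y)\le-s|\xi|^2+O(s^2).$$
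So the reversed extremal blows up to the ray $s\mapsto-s\xi$. In the same way, the other one blows up to $s\mapsto-s\eta$. When both are nonconstant, their angle is therefore the angle between $\bar b_T^\phi(y)$ and $\bar b_T^\psi(y)$.

For small $T$, hinge comparison and the law of cosines of the model plane give
$$d(x^\phi,x^\psi)^2\le T^2|\bar b_T^\phi-\bar b_T^\psi|^2-\frac k3T^4|\bar b_T^\phi\wedge\bar b_T^\psi|^2+CT^5$$
a.e. on $\operatorname{supp}f$. This is trivial if one extremal is constant. On the other hand, $Q_T\theta(x^\psi)\le\theta(x^\phi)+d(x^\phi,x^\psi)^2/2T$. Hence $\mathcal D(T)\ge\frac k6T^3\int f|Y\wedge Z|^2+o(T^3)$.

Let $\mathbf S$ be $\mathbf R$ minus the tensor of constant curvature $k$. By Lem. 17,
$$\mathbf S(Y,Z,Z,Y)\ge-3|\nabla_ZY|^2m\quad\text{in }U\tag{7.1}$$
for all gradients $Y,Z$ of functions in $\mathcal T_c$.

We remove the right side by Bakry's device of composing with polynomials, cf. [32]. Let $(g_i)$ be any sequence in $\mathcal T_c$ that is dense in $W^{1,2}$. By (7.1) and polarization, each $\mathbf S(\nabla g_i,\nabla g_j,\nabla g_p,\nabla g_q)$ is a Radon measure in $U$. Fix $g=(g_1,\dots,g_l)$, and write the resulting array of measures as $s\,m+s^\perp m^\perp$ with $m^\perp\perp m$. Applying (7.1) to rational linear combinations of the $g_i$ shows that, $m^\perp$-a.e., $s^\perp(\xi,\eta,\eta,\xi)\ge0$ for all $\xi,\eta\in\mathbb R^l$.

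Next take $\psi=P(g)$ and $\theta=\eta\cdot g$, where $P$ is a polynomial of degree at most two with $P(0)=0$. By multilinearity,
$$s\big(DP(g),\eta,\eta,DP(g)\big)\ge-3|Z|^2\Big|\sum\partial_iP(g)\nabla^2g_i+\sum\partial_{ij}P(g)\,dg_i\otimes dg_j\Big|^2\quad m\text{-a.e.}$$
By density of rational coefficients, one null set serves for all $P$ and $\eta$. At a.e. $x$, the vectors $\nabla g_1,\dots,\nabla g_l$ span $\mathbb R^n$ for all large $l$. Given $\xi$, we can then choose $P$ such that $DP(g(x))=\xi$ and the right side vanishes at $x$. Therefore, a.e., $s(\xi,\eta,\eta,\xi)\ge0$ for all $l$ and all $\xi,\eta$.

By multilinearity, $\mathbf S(V,W,W,V)\ge0$ whenever $V,W$ are combinations of the $\nabla g_i$ with coefficients in $\mathcal T$. The sequence may contain any prescribed finite subset of $\mathcal T_c$. Locality and approximation now give $\sec\ge k$ in $U$. ∎

The local form of the theorem shows that the optimal curvature bound of an Alexandrov space is insensitive to closed null sets.

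**Corollary 19.** *If an Alexandrov space has $\operatorname{curv}\ge k$ in an open set of full measure, then it has $\operatorname{curv}\ge k$ everywhere.*

*Proof.* By Thm. 18 on the whole space, $\mathbf R(X,Y,Y,X)$ is a measure with nonnegative singular part. By Thm. 18 on the open set, its density is at least $k|X\wedge Y|^2$ a.e. We conclude by Thm. 16. ∎

## 8. Application to conformal deformations of Alexandrov spaces

For a positive continuous function $h$ on a connected open set $U$, we define
$$d_h(x,y)=\inf\int\frac{|\dot\gamma|}{h(\gamma)}\,dt,$$
where the infimum is over Lipschitz curves in $U$ from $x$ to $y$. We write $\boldsymbol\Delta h\ge-Cm$ if $\int\langle\nabla h,\nabla f\rangle\le C\int f$ for all compactly supported Lipschitz functions $f\ge0$.

Assume first that
$$h:M\to(0,\infty)\text{ is Lipschitz, constant outside a compact set, and }\boldsymbol\Delta h\ge-Cm.\tag{8.1}$$
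Then $w=-\log h$ is bounded and Lipschitz, and its Laplacian is a measure bounded above by a multiple of $m$. Under these conditions, the time change theorem of Han and Sturm [20] states that
$$M'=(M,d_h,h^{-2}m)$$
is an $\mathrm{RCD}(K',N+1)$ space for some $K'\in\mathbb R$. We mark its objects with a prime. For a bilinear form $\mathbf B$, set
$$\operatorname{tr}_{X,Y}\mathbf B=|Y|^2\mathbf B(X,X)+|X|^2\mathbf B(Y,Y)-2\langle X,Y\rangle\mathbf B(X,Y).$$

**Lemma 20.** *Under (8.1), the spaces $M$ and $M'$ have the same classes $\mathcal A,\mathcal T,\mathcal V$. For $X,Y\in\mathcal V$ and $f\in\mathcal T_c$,*
$$\mathbf R'(X,Y,Y,X)(f)=\mathbf R(X,Y,Y,X)(h^{-4}f)+\operatorname{tr}_{X,Y}\mathbf H[h](h^{-5}f)-\int h^{-6}f|\nabla h|^2|X\wedge Y|^2.$$

*Proof.* The two spaces have the same Dirichlet energy. Identifying vector fields as derivations, we have
$$\langle\cdot,\cdot\rangle'=e^{2w}\langle\cdot,\cdot\rangle,\quad\nabla'g=e^{-2w}\nabla g,\quad\Delta'=e^{-2w}\Delta,\quad\operatorname{div}'X=\operatorname{div}X+2Xw.$$
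Since $e^{\pm2w}\in\mathcal A+\mathbb R$, the classes agree. Both connections are metric and torsion free, so Koszul's formula gives $\nabla'_X=\nabla_X+S_X$, where
$$S_XV=(Xw)V+(Vw)X-\langle X,V\rangle\nabla w.$$
As $S_X+S_X^{\mathsf T}=2(Xw)\operatorname{Id}$, Def. 1 yields
$$\mathbf D'_XV(W)=\mathbf D_XV(e^{4w}W)+\int e^{4w}\langle S_XV,W\rangle.$$
Put $\tilde f=e^{4w}f$. Then $\mathbf R'(X,Y,Y,X)(f)-\mathbf R(X,Y,Y,X)(\tilde f)$ equals
$$(\mathbf D_XS_YY-\mathbf D_YS_XY)(\tilde fX)+\int\tilde f\big\langle S_X\nabla_YY-S_Y\nabla_XY-S_{[X,Y]}Y+[S_X,S_Y]Y,X\big\rangle.\tag{8.2}$$

Keep $\tilde f$ fixed, and regard (8.2) as a function of $\nabla w$. If $w\in\mathcal T+\mathbb R$, then $S_YY,S_XY\in\mathcal V$ and the Leibniz rule applies. As in the smooth case, (8.2) becomes
$$\int\tilde f\Big(\operatorname{tr}_{X,Y}(dw\otimes dw-\nabla^2w)-|\nabla w|^2|X\wedge Y|^2\Big).\tag{8.3}$$
Write $\mathbf H[w]$ in place of $\nabla^2w\,m$. Then (8.2) and (8.3) are both continuous under bounded $L^2$ convergence of $\nabla w$. By mollification, they agree for our Lipschitz function $w$. The chain rule (2.4) for $h=e^{-w}$ gives the stated formula. ∎

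Now let $M$ be an $n$-dimensional Alexandrov space and $m=\mathcal H^n$. We use the convention of [30]. If $\partial M=\emptyset$, a function $h$ is *semiconvex* if it is locally Lipschitz and locally satisfies $h''\ge-C$. If $\partial M\neq\emptyset$, this is required of the even extension of $h$ to the double of $M$. A function is *semiconcave* if its negative is semiconvex.

A semiconvex function locally satisfies $\boldsymbol\Delta h\ge-Cm$. For spaces without boundary see [31, 35]. The general case follows by testing with even functions on the double.

**Theorem 21 (Conformal deformation).** *Let $U$ be a connected open subset of an Alexandrov space, with $\operatorname{curv}\ge k$ in $U$. Let $h:U\to(0,\infty)$ be semiconvex, with $h''\ge\lambda$ for a continuous function $\lambda$. Let $\kappa\in\mathbb R$ satisfy*
$$kh^2+2\lambda h-|\nabla h|^2\ge\kappa\quad\text{a.e. in }U.$$
*Then $(U,d_h)$ has $\operatorname{curv}\ge\kappa$. In particular, if it is complete, it is an Alexandrov space of curvature at least $\kappa$.*

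*Proof.* Fix $x\in U$ and a small ball $B\Subset U$ centered at $x$. Let $\chi\in\mathcal T_c(B)$ be a cutoff equal to $1$ on a neighborhood $U_0$ of $x$. Set $c=\frac12\inf_Bh$ and
$$\tilde h=\max\big(h-(1-\chi)\sup\nolimits_Bh,\ c\big)\ \text{ in }B,\qquad\tilde h=c\ \text{ elsewhere}.$$
This function equals $h$ on $U_0$ and $c$ outside $\operatorname{supp}\chi$. Since $\Delta\chi$ is bounded and a maximum of two subsolutions is a subsolution, $\tilde h$ satisfies (8.1). The metrics $d_h$ and $d_{\tilde h}$ agree near $x$. Let $M'$ be the RCD space associated with $\tilde h$.

By Lem. 11, the form $\mathbf B=\mathbf H[h]-\lambda\langle\cdot,\cdot\rangle m$ is nonnegative in $U_0$. For $X,Y\in\mathcal V$ and $\delta>0$, put $z=|X|^2+\delta$ and $\hat Y=Y-z^{-1}\langle X,Y\rangle X\in\mathcal V$. Then
$$\operatorname{tr}_{X,Y}\mathbf B+\delta\,\mathbf B(Y,Y)=z\,\mathbf B(\hat Y,\hat Y)+\big(|Y|^2-z^{-1}\langle X,Y\rangle^2\big)\mathbf B(X,X)\ge0.$$
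Letting $\delta\to0$, we get $\operatorname{tr}_{X,Y}\mathbf H[h]\ge2\lambda|X\wedge Y|^2m$ in $U_0$.

By Thm. 18 on $M$, we also have $\sec\ge k$ in $U_0$. For $0\le f\in\mathcal T_c(U_0)$, Lem. 20 now gives
$$\mathbf R'(X,Y,Y,X)(f)\ge\int fh^{-6}\big(kh^2+2\lambda h-|\nabla h|^2\big)|X\wedge Y|^2\,dm\ge\kappa\int f\,\big(|X\wedge Y|'\big)^2\,dm'.$$
By Thm. 18 on $M'$, the deformed metric has $\operatorname{curv}\ge\kappa$ in $U_0$. ∎

**Corollary 22.** *Let $w$ be a semiconcave function on an Alexandrov space $M$ of curvature at least $k$. Then the length element $e^w\,ds$ defines a metric of curvature locally bounded below. If $M$ is compact, $w''\le\Lambda$ and $|\nabla w|\le L$, the result is an Alexandrov space of curvature at least*
$$\min_Me^{-2w}(k-2\Lambda-L^2).$$

*Proof.* The function $h=e^{-w}$ is semiconvex, and $w''\le\Lambda$ implies $h''\ge-\Lambda h$. Apply Thm. 21 on relatively compact balls, or on $M$ if it is compact. ∎

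**Remark 23.**

1. The bound in Thm. 21 is sharp. On $\mathbb R^n$, $n\ge2$, the function $h=(1+\kappa|x|^2)/2$ gives equality in the hypothesis. Where $h>0$, the metric $d_h$ has constant curvature $\kappa$.
2. The convention at the boundary is necessary. On the half-plane $\{x_2\ge0\}$, the affine function $w=x_2$ produces a space locally isometric to the complement of an open disc. Geodesics branch in this space.

## 9. Conclusions

Our results are the following.

1. A net of regularized extremals can take the place of a net of smooth metrics. The second variation is computed on the net, and its standard part holds along almost every extremal of an $\mathrm{RCD}(K,N)$ space.
2. On all such spaces, distributional and Alexandrov lower curvature bounds coincide locally. In particular, the distributional bound does not depend on which $\mathrm{RCD}(K,N)$ reference measure is used to define it.
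3. Lower curvature bounds of Alexandrov spaces behave under semiconcave conformal deformations as they do on Riemannian manifolds.

Two questions are not addressed here.

4. The tensor $\mathbf R$ is also defined for $N=\infty$. We used $N<\infty$ in (3.4) and in Thms. 3 and 4, so our proof does not cover that case.
5. Conformal factors that are not locally Lipschitz, such as those that create cone points, would need a different version of Lem. 20.
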